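\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\title[Second moment and non-vanishing]{The second moment and non-vanishing of central values of certain $L$-functions on $\GL(2)\times\GL(3)$}
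\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fix an even Hecke--Maass cusp form $\phi$ on $\SL_2(\Z)$, and let $f$ run over the holomorphic Hecke cusp forms of level one and weight $K\le k<2K$, a family of size $\asymp K^2$. We prove that the second moment of $L(1/2,\phi\times\Ad f)$ is $O(K^{2+\e})$, as the Lindel\"of hypothesis predicts. We deduce that at least $K^{2-\e}$ of these central values are non-zero. Sugiyama and Tsuzuki obtained $\gg K$ non-zero values under the assumption $L(1/2,\phi)\ne0$, which is not needed here.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Throughout, $\phi$ is a fixed even Hecke--Maass cusp form on $\SL_2(\Z)$, with Laplace eigenvalue $1/4+t_\phi^2$ $(t_\phi>0)$ and Hecke eigenvalues $\la(n)$. For even $k$, let $H_k$ be an orthonormal Hecke basis of $S_k(\SL_2(\Z))$. We normalize the eigenvalues $\la_f(n)$ of $f\in H_k$ so that $\la_f(p)=2\cos\theta_{f,p}$ with $\theta_{f,p}\in[0,\pi]$. Then $L(s,\phi\times\Ad f)=\prod_pL_p(s,\theta_{f,p})$, where
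$$L_p(s,\theta)=\prod_{j=-1}^1\bigl(1-\la(p)e^{2ij\theta}p^{-s}+e^{4ij\theta}p^{-2s}\bigr)^{-1}.$$
The product of this $L$-function with
$$\gamma_k(s)=\prod_\pm\Gamma_{\mathbb C}(s+k-1\pm it_\phi)\,\Gamma_\R(s+1\pm it_\phi)$$
is entire, bounded in vertical strips and invariant under $s\mapsto1-s$ (\cite{GJ}, \cite{JPSS}; see \cite{DM} for the gamma factor and the sign). We study the central values over the family
$$\cF(K)=\bigcup_{K\le k<2K}H_k,\qquad\#\cF(K)\asymp K^2.$$
The low-lying zeros indicate even orthogonal symmetry \cite{DM}, so almost all of these values should be non-zero.

The values govern the mass distribution of $f$. If $\mu_f(\phi)$ denotes the integral of $\phi\,|f|^2y^k$ over the modular surface, Watson's formula \cite{Watson} gives
\begin{equation}\label{watson}
|\mu_f(\phi)|^2\asymp\frac{L(1/2,\phi)\,L(1/2,\phi\times\Ad f)}{k\,L(1,\sym^2f)^2}.
\end{equation}
Luo and Sarnak \cite{LS} evaluated the variance of $\mu_f(\phi)$. Sugiyama and Tsuzuki \cite{ST} combined this with a trace formula for $\sum_f\mu_f(\phi)\la_f(n)$ in order to bound
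$$N_{\phi,n}(K)=\#\{f\in\cF(K)\mid\la_f(n)\ne0,\ L(1/2,\phi\times\Ad f)\ne0\}$$
from below. They proved $N_{\phi,n}(K)\gg K$, with an explicit constant, provided that $-4n$ is a fundamental discriminant and $L(1/2,\phi)L(1/2,\phi\otimes\chi_{-4n})\ne0$. We know of no improvement of the exponent in the literature. Dividing the first moment by the convexity bound $k^{1+\e}$ gives the same exponent, and Soundararajan's weak subconvexity \cite{Sound} gains only a power of $\log K$.

Much more is known when $\phi$ is replaced by the Eisenstein series, so that the central value becomes $L(1/2,\sym^2f)^2$. Khan \cite{Khan} and Balkanova--Frolenkov \cite{BF} obtained a positive proportion of non-vanishing in that case. They use the fact that the square root of the central value is an $L$-value with non-zero mean. This has no counterpart for a cusp form, and we go to the second moment of the degree $6$ $L$-function instead.

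\begin{thm}\label{main}
Let $\phi$ be any even Hecke--Maass cusp form on $\SL_2(\Z)$ and let $n$ be any positive integer. There is $c_0=c_0(\phi,n)>0$ such that, for every $\e>0$ and all $K\ge K(\phi,n,\e)$,
$$\#\{f\in\cF(K)\mid\la_f(n)\ne0,\ L(1/2,\phi\times\Ad f)\ge c_0\}\ge K^{2-\e}.$$
In particular, $N_{\phi,n}(K)=K^{2-o(1)}$.
\end{thm}

The exponent $2$ is best possible, and the hypotheses of \cite{ST} on $L(1/2,\phi)$ and on $n$ have been removed. We do not obtain a positive proportion; see the remark in \S4.

\subsection{Description of main results}
We write $e(x)=e^{2\pi ix}$, and $\delta(\mathrm P)$ for the indicator of a condition $\mathrm P$. A star restricts a sum to units, $\bar d$ is the inverse of $d$, and $S(m,n;c)$ is the Kloosterman sum.

A function on $(0,\infty)^r$ is called \emph{admissible} if it is taken from a bounded subset of $C_c^\infty((0,\infty)^r)$. Thus its support lies in a fixed compact set and each derivative has a fixed bound. Implied constants may depend on this subset and on $\phi$. By Fourier expansion, an admissible function is a linear combination of products of admissible functions of one variable, with coefficients of bounded $\ell^1$-norm. A sum weighted by an admissible $V(n/N)$ is empty unless $N\gg1$, which we always assume. Dyadic decompositions are smooth.

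We write $A\preceq B$ if $A\ll_\e X^\e B$ for every $\e>0$, where $X$ is $2$ plus the sum of the numerical parameters involved. A quantity is \emph{negligible} if it is $O_A(K^{-A})$ for all $A$.

\subsubsection{A sum of Kloosterman sums}
The main work lies in the following estimate.

\begin{thm}\label{kloost}
For admissible $V$,
$$\sum_{4\mid c}\sum_{m,n}\la(m)\la(n)S(m^2,n^2;c)\,e\Bigl(\pm\frac{2mn}c\Bigr)V\Bigl(\frac mN,\frac nN,\frac cC\Bigr)\preceq C^{1/2}(N^2+C^2).$$
\end{thm}

In the critical range $C=N=K^2$ this saves a factor $N$ over Weil's bound. The proof begins with the Fourier expansion of $S(m^2,n^2;c)e(2mn/c)$, which is familiar from work on symmetric squares (\cite{IM}, \cite{Khan}, \cite{KY}, \cite{Young}). After Voronoi summation in $m$, the summand is roughly $\la(m)\la(n)(\frac{mn}c)e(m\bar n/c)$. Reciprocity then leads to the mean square over $\ell$ of sums $\sum_n\la(n)S_\nu(\ell,1;n)/n$. Here $S_\nu$ is a Kloosterman sum with a multiplier $\nu$, and the Hecke eigenvalue is evaluated at its \emph{modulus}.

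We bound this mean square by lengthening the sum over $\ell$ and dualizing twice, which returns a shorter sum of the same kind. The iteration on the exponent is modelled on Heath-Brown's quadratic large sieve \cite{HB}. The alternation of Poisson summation with the functional equation of a fixed cusp form comes from X.~Li's work on quadratic twists \cite{Li}. To close the recursion in our setting, we prove the bound uniformly for all unitary multipliers (Proposition~\ref{meansq}).

\subsubsection{Moments}
Theorem~\ref{kloost} yields the Lindel\"of hypothesis in mean square.

\begin{thm}\label{second}
For every $\e>0$,
$$\sum_{f\in\cF(K)}L(1/2,\phi\times\Ad f)^2\ll_{\phi,\e}K^{2+\e}.$$
\end{thm}

We recall that $k^{-\e}\ll L(1,\sym^2f)\ll k^\e$ (\cite{HL}). Hence \eqref{watson} also gives
$$\sum_{f\in\cF(K)}|\mu_f(\phi)|^4\ll K^\e.$$

We also need a first moment. Set $\omega_f=2\pi^2/((k-1)L(1,\sym^2f))$ and
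$$\varrho(n)=\prod_{p^v\|n}\frac1{L_p(1,\sym^2\phi)}\,\frac2\pi\int_0^\pi L_p(1/2,\theta)\sin^2((v+1)\theta)\,d\theta.$$
Since $|\la(p)|<p^{1/2}+p^{-1/2}$, we have $L_p(1/2,\theta)>0$, and therefore $\varrho(n)>0$.

\begin{thm}\label{first}
For fixed $n\in\N$ and $u\in C_c^\infty(0,\infty)$,
\begin{multline*}
\sum_{k\in2\N}u\Bigl(\frac{k-1}K\Bigr)\sum_{f\in H_k}\omega_f\la_f(n)^2L(1/2,\phi\times\Ad f)\\
=\varrho(n)L(1,\sym^2\phi)K\int_0^\infty u(x)\,dx+O(K^{1/2}).
\end{multline*}
\end{thm}

This is a routine computation. For $n=1$ and $L(1/2,\phi)\ne0$ it amounts to the variance formula of \cite{LS}.

\subsection{Organization}
Theorem~\ref{kloost} is proved in \S2. The two transformations used in the recursion are set up in \S2.1 and \S2.2. The recursion is carried out in \S2.3 and applied in \S2.4. In \S3 we prove Theorems~\ref{second} and~\ref{first}, and in \S4 we deduce Theorem~\ref{main}.

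\section{Proof of Theorem~\ref{kloost}}

Put $\la(x)=0$ for $x\notin\N$, and $\la^*(n)=\sum_{d\mid n}|\la(d)|$. The Hecke relation
\begin{equation}\label{hecke}
\la(Jn)=\sum_{d\mid J}\mu(d)\la(J/d)\la(n/d),
\end{equation}
the Rankin--Selberg bound and the Kim--Sarnak bound $\la(n)\ll n^{7/64+\e}$ \cite{Kim} give
\begin{equation}\label{lastar}
\la^*(mn)\preceq\la^*(m)\la^*(n),\qquad\sum_{n\le x}\la^*(n)^2\preceq x,\qquad\la^*(n)^2\ll n^{1/2}.
\end{equation}
For $(a,q)=1$ and admissible $V$, the Voronoi formula \cite[Theorem A.4]{KMV} reads
\begin{equation}\label{voronoi}
\sum_n\la(n)e\Bigl(\frac{an}q\Bigr)V\Bigl(\frac nN\Bigr)=\frac Nq\sum_{\eta=\pm1}\sum_n\la(n)e\Bigl(-\frac{\eta\bar an}q\Bigr)V^\eta\Bigl(\frac{nN}{q^2}\Bigr).
\end{equation}
Here $V^\eta(y)=\int V(x)\mathcal J^\eta(4\pi\sqrt{xy})\,dx$, where $\mathcal J^{+1}$ and $\mathcal J^{-1}$ are constant multiples of $J_{2it_\phi}-J_{-2it_\phi}$ and $K_{2it_\phi}$ respectively. These functions are bounded, and integration by parts gives $y^j(V^\eta)^{(j)}(y)\ll_{j,A}(1+y)^{-A}$. We set
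$$\varpi(y)=y^{1/2}(1+y)^{-10}.$$

\subsection{Reflection}
A \emph{kernel} is a function $\kappa(d;c)$ of $c\in\N$ and $d\in(\Z/c\Z)^\times$ with $|\kappa|\le2$. For $g\in\N$ we define a new kernel by
$$\kappa_g(d;c)=\frac1g\sums_{\substack{d'\bmod gc\\d'\equiv d\ (c)}}\kappa(d';gc).$$
Then $(\kappa_g)_{g'}=\kappa_{gg'}$. We study the sums
$$T(\kappa;M,N,C)=\frac1{C\sqrt{MN}}\sum_c\sums_{d\bmod c}\kappa(d;c)\sum_{m\equiv\pm dn\ (c)}\la(m)\la(n)V\Bigl(\frac mM,\frac nN,\frac cC\Bigr).$$
A bound for $T$ is always asserted for both signs and all admissible $V$. We abbreviate
$$Z=\sqrt{MN},\qquad r_t=t^{-1}\sqrt{N/M}+t\sqrt{M/N},\qquad\sigma'=\frac\sigma{1+2\sigma}.$$
The congruence has at most $(n,c)$ solutions $d$, so trivially
\begin{equation}\label{trivial}
T(\kappa;M,N,C)\preceq Z.
\end{equation}

\begin{lem}\label{reflect}
Let $t\in\N$, $B>0$ and $0<\sigma\le1$. Suppose that
\begin{equation}\label{hyp}
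T(\kappa_g;M,N,C)\preceq B\,(t,g)^{1/2}r_tZ^\sigma\qquad\text{for all }g,M,N,C.
\end{equation}
\begin{enumerate}
\item Then \eqref{hyp} holds with $(C^2/Z)^\sigma$ in place of $Z^\sigma$.
\item If \eqref{hyp} also holds with $Z^{\sigma'}+Z/C$ in place of $Z^\sigma$, then it holds with $Z^{\sigma'}$ in place of $Z^\sigma$.
\end{enumerate}
The new implied constants depend only on the given ones.
\end{lem}

\begin{proof}
Detect the congruence by $c^{-1}\sum_{g_1q=c}\sum^*_{a\bmod q}e(a(m\mp dn)/q)$ and apply \eqref{voronoi} in both variables. The sum over $a$ becomes a Ramanujan sum, which we expand by
\begin{equation}\label{ram}
\sums_{a\bmod q}e(ax/q)=\sum_{g_2c'=q}\mu(g_2)\,c'\,\delta(c'\mid x).
\end{equation}
After interchanging the names of the dual variables, the inner sum of $T$ becomes
$$\sum_{g_1g_2c'=c}\frac{\mu(g_2)MN}{g_1g_2q^2}\sum_{\eta_1,\eta_2}\ \sum_{m\equiv\pm\eta_1\eta_2dn\ (c')}\la(m)\la(n)V^{\eta_1,\eta_2}\Bigl(\frac{nM}{q^2},\frac{mN}{q^2},\frac cC\Bigr),$$
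where $q=g_2c'$. Summing $\kappa_g(d;c)$ over a class modulo $c'$ gives $g_1g_2\,\kappa_{gg_1g_2}(d;c')$. We decompose dyadically into $m\asymp M'$ and $n\asymp N'$, and obtain
$$T(\kappa_g;M,N,C)\ll\sum_{\eta_1,\eta_2}\sum_{g_1g_2\ll C}\sum_{M',N'}\frac{\varpi(y_1)\varpi(y_2)}{g_1g_2}\Bigl|T\Bigl(\kappa_{gg_1g_2};M',N',\frac C{g_1g_2}\Bigr)\Bigr|,$$
with $y_1=g_1^2M'N/C^2$ and $y_2=g_1^2N'M/C^2$. The values of $r_t$ and $Z$ belonging to $(M',N')$ are at most
$$\bigl(\sqrt{y_1/y_2}+\sqrt{y_2/y_1}\bigr)r_t\qquad\text{and}\qquad\sqrt{y_1y_2}\,C^2/Z.$$
Insert \eqref{hyp}. The sums over $M',N'\gg1$ cost only logarithms. Since $(t,gg')\le(t,g)(t,g')$ and $\sum_{g'\ll C}(t,g')^{1/2}/g'\preceq1$, assertion (1) follows.

For (2), use the additional hypothesis if $C\ge Z^{1-\sigma'}$. Otherwise use (1) and the identity $\sigma(1-2\sigma')=\sigma'$.
\end{proof}

\subsection{Kernels attached to unitary representations}
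Let $\Gamma=\SL_2(\Z)$. Its metaplectic cover $\tilde\Gamma$ consists of the pairs $(\gamma,j)$, where $\gamma=\mat abcd\in\Gamma$ and $j(z)$ is a holomorphic square root of $cz+d$ on the upper half-plane. The product is
$$(\gamma_1,j_1)(\gamma_2,j_2)=(\gamma_1\gamma_2,\ j_1(\gamma_2z)j_2(z)).$$
Put $U=(\mat1101,1)$, and let $\zeta$ be the central element $(-1_2,i)$. If $c>0$, let $\tilde\gamma$ be the lift of $\gamma$ with $0<\arg j<\pi/2$. This lift is compatible with left and right multiplication by $U$. If $\gamma_1$ and $\gamma_2$ have positive lower left entries, then comparing arguments gives
\begin{equation}\label{cocycle}
\tilde\gamma_1\tilde\gamma_2=\begin{cases}\widetilde{\gamma_1\gamma_2}&\text{if $\gamma_1\gamma_2$ has positive lower left entry},\\ \zeta&\text{if }\gamma_1\gamma_2=-1_2.\end{cases}
\end{equation}

Let $(\nu,\cH)$ be a finite-dimensional unitary representation of $\tilde\Gamma$. A \emph{marked vector} is a pair $(\xi,h)\in\cH\times[-16,16]$ with $\|\xi\|\le1$ and $\nu(U)\xi=e(h)\xi$. Two marked vectors $(\xi,h)$ and $(\xi',h')$ define the kernel
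\begin{equation}\label{kdef}
\kappa(d;c)=\langle\nu(\tilde\gamma)\xi,\xi'\rangle\,e\Bigl(-\frac{hd+h'a}c\Bigr),\qquad\gamma=\mat abcd.
\end{equation}
The right-hand side is unchanged if $\tilde\gamma$ is multiplied by $U$ on either side, so it depends only on $c$ and $d\bmod c$. Let $\cK$ be the set of all these kernels, for all $\nu$. Every estimate below is uniform in $\nu$ and in the marked vectors.

We denote the normalized Gauss sum by $\fg(d;c)=c^{-1/2}\sum_{x\bmod c}e(dx^2/c)$.

\begin{lem}\label{closure}
If $\kappa\in\cK$ has marks $h,h'$ and $g\in\N$, then $\delta(g\mid c)\kappa(d;c)$ lies in $\cK$ with the same marks, and $\kappa_g$ lies in $\cK$ with marks $h/g,h'/g$. For $h\in\{1,4,16\}$, the kernel
$$\vartheta^h(d;c)=2^{-1/2}\fg(d;c)e(-hd/c)$$
lies in $\cK$ with marks $h,0$.
\end{lem}

\begin{proof}
For the first assertion, tensor $\nu$ with the permutation representation on $\Gamma/\Gamma_0(g)$, and tensor $\xi,\xi'$ with the identity coset.

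Next let $\tilde\Gamma^0(g)$ be the subgroup defined by $g\mid b$. The map
$$\iota:\bigl(\mat abcd,j(z)\bigr)\mapsto\bigl(\mat a{b/g}{gc}d,j(gz)\bigr)$$
is a homomorphism from $\tilde\Gamma^0(g)$ to $\tilde\Gamma$. Let $\nu_g$ be the representation of $\tilde\Gamma$ induced from $\nu\circ\iota$. Its space is the orthogonal sum of the translates of $\cH$ by $\tilde\Gamma/\tilde\Gamma^0(g)$. The vector
$$\xi_g=g^{-1/2}\sum_{l\bmod g}e(-lh/g)\,\nu_g(U^l)\xi$$
has norm $\|\xi\|$ and mark $h/g$. Define $\xi'_g$ in the same way. The kernel attached to $\xi_g,\xi_g'$ is
$$\frac1g\sum_{l,l'\bmod g}\langle\nu_g(U^{-l'}\tilde\gamma U^l)\xi,\xi'\rangle\,e\Bigl(-\frac{h(d+lc)+h'(a-l'c)}{gc}\Bigr).$$
A term vanishes unless $(a-l'c)(d+lc)\equiv1\pmod{gc}$, and then it equals $\kappa(d+lc;gc)$. So this kernel is $\kappa_g$.

Finally, let $\theta_r(z)=\sum_{n\equiv r\,(2)}e(n^2z/4)$ and $\Theta={}^t(\theta_0,\theta_1)$. The classical formulas
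$$\Theta(z+1)=\mat100i\Theta(z),\qquad\Theta(-1/z)=\sqrt{z/2i}\,\mat111{-1}\Theta(z)$$
show that $\Theta(\gamma z)=j(z)\nu(\gamma,j)\Theta(z)$ for a unitary representation $\nu$. Write $\gamma z=a/c-1/(c(cz+d))$ and let $z\to i\infty$. We find that the upper left entry of $\nu(\tilde\gamma)$ is $e(-1/8)2^{-1/2}\fg(a;c)$. Since $\fg(a;c)=\fg(d;c)$, the last assertion follows.
\end{proof}

Fractions $x=u/n$ are written in lowest terms with $n\ge1$. Choose $\gamma_x=\mat u*nv\in\Gamma$, and for a marked vector $(\xi,h)$ put
$$Y_\xi(x)=e(-hv/n)\,\nu(\tilde\gamma_x)\xi.$$
This does not depend on the choice of $\gamma_x$, and $Y_\xi(x+1)=\nu(U)Y_\xi(x)$. The next lemma is the reciprocity law for our kernels.

\begin{lem}\label{recip}
Fix a sign. There is a bijection between
\begin{itemize}
\item pairs $(x,x')=(u/n,u'/m)$ with $\pm(x'-x)>0$, modulo simultaneous translation by $\Z$, and
\item quadruples $(c,d,m,n)$ with $c,m,n\in\N$ and $d\in(\Z/c\Z)^\times$, such that $(m,n)$ is a primitive vector of the lattice defined by $m\equiv\pm dn\pmod c$.
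\end{itemize}
Under this bijection $\pm c=u'n-um=mn(x'-x)$, and the kernel \eqref{kdef} satisfies
$$\kappa(d;c)=\langle Y_{\xi_\pm}(x),Y_{\xi'}(x')\rangle\,e\Bigl(\mp\frac{hm}{nc}\mp\frac{h'n}{mc}\Bigr),\qquad\xi_+=\xi,\quad\xi_-=\nu(\zeta)\xi.$$
\end{lem}

\begin{proof}
Let $(n,v)$ and $(m,v')$ be the bottom rows of $\gamma_x$ and $\gamma_{x'}$. Put $\gamma=\pm\gamma_{x'}^{-1}\gamma_x=\mat abcd$. Then $c=\pm(u'n-um)>0$, and comparing bottom rows gives
\begin{equation}\label{rows}
\pm m=nd-vc,\qquad\pm n=ma+v'c.
\end{equation}
The first equation identifies the pairs $(n,v)\in\Z^2$ with the vectors $(m,n)$ of the lattice, so that coprime pairs correspond to primitive vectors. Conversely, a quadruple and a choice of $\gamma$ determine $(n,v)$. They therefore determine $\gamma_x$ up to a translation on the left, and then $\gamma_{x'}=\pm\gamma_x\gamma^{-1}$. This gives the bijection.

By \eqref{cocycle}, $\tilde\gamma_{x'}^{-1}\tilde\gamma_x$ equals $\tilde\gamma$ for the upper sign and $\zeta^{-1}\tilde\gamma$ for the lower sign. The formula for $\kappa$ follows on solving \eqref{rows} for $v/n$ and $v'/m$.
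\end{proof}

For a finitely supported function $\alpha$ on $\Q/\Z$ and for $\ell\in\R$, define
$$W_\alpha(\ell)=\lim_{H\to\infty}\frac1H\sum_{0\le x<H}\alpha(x)Y_\xi(x)e(-\ell x),\qquad F(\alpha;L)=\sum_{|\ell|\le L}\|W_\alpha(\ell)\|^2.$$
Thus $W_\alpha(\ell)$ is the projection of the sum over $0\le x<1$ to the $e(\ell)$-eigenspace of $\nu(U)$. In particular it vanishes outside finitely many classes $\ell\bmod1$. Let $W'_{\alpha'}$ be formed in the same way from $\xi'$. For a Schwartz function $w$, with $\hat w(y)=\int w(x)e(-xy)\,dx$, Poisson summation on each eigenspace gives
\begin{multline}\label{poisson}
\sum_{(x,x')\in\Q^2/\Z}\alpha(x)\overline{\alpha'(x')}\,\langle Y_\xi(x),Y_{\xi'}(x')\rangle\,w(L(x'-x))\\
=\frac1L\sum_\ell\hat w\Bigl(\frac\ell L\Bigr)\langle W_\alpha(\ell),W'_{\alpha'}(\ell)\rangle.
\end{multline}

\subsection{A mean square estimate}
For $0\le\sigma\le1$, consider the following two statements.
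\begin{itemize}
\item[$\mathbf T(\sigma)$:] $T(\kappa;M,N,C)\preceq r_1Z^\sigma$ for all $\kappa\in\cK$.
\item[$\mathbf F(\sigma)$:] $F(\alpha;L)\preceq L+N^{1+\sigma}$ for all marked vectors, all $L>0$, and all $\alpha(u/n)=N^{-1}\la(n)V(n/N)$ with $V$ admissible.
\end{itemize}

\begin{prop}\label{meansq}
Both $\mathbf T(0)$ and $\mathbf F(0)$ hold.
\end{prop}

The proof needs two lemmas, which we state in the generality required in \S2.4.

\begin{lem}\label{variant}
Assume $\mathbf F(\sigma)$. Let $J,D,b\in\N$, let $\chi$ be a real character modulo a divisor $s$ of $D$, and let
$$\alpha(u/n)=N^{-1}\delta\bigl(D\mid n,\ (n/D,b)=1\bigr)\chi(un/D)\la(Jn/D)V(n/N).$$
Then $F(\alpha;L)\preceq sD^{-1}\la^*(J)^2(L+N^{1+\sigma})$.
\end{lem}

\begin{proof}
First let $J=b=s=1$. Take $\nu_D$ and $\xi_D$ from the proof of Lemma~\ref{closure}, and let $\Pi$ be the orthogonal projection onto $\cH$. Let $y=u/n'$. If $(u,D)>1$, no choice of $\gamma_y$ lies in $\Gamma^0(D)$, so $\Pi Y_{\xi_D}(y)=0$. If $(u,D)=1$, we may choose $\tilde\gamma_y=\iota^{-1}(\tilde\gamma_{y/D})$, and then $\Pi Y_{\xi_D}(y)=D^{-1/2}Y_\xi(y/D)$. Hence
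$$W_\alpha(\ell)=D^{1/2}\,\Pi\,\widetilde W(\ell/D),$$
where $\widetilde W$ is formed from $\xi_D$ and the function $(N/D)^{-1}\la(n')V(Dn'/N)$. The vector $\widetilde W(\ell/D)$ lies in an eigenspace of $\nu_D(U)$, and the $D$ spaces $\nu_D(U^l)\cH$ with $0\le l<D$ are orthogonal. So $D\|\Pi\widetilde W\|^2\le\|\widetilde W\|^2$. Now $\mathbf F(\sigma)$ at $(L/D,N/D)$ proves this case.

Next let $s=1$, with $J$ and $b$ arbitrary. Apply \eqref{hecke}, and remove the coprimality condition by multiplying the Dirichlet series of $\la$ by $\prod_{p\mid b}(1-\la(p)p^{-z}+p^{-2z})$. This gives
$$\la(Jr)\,\delta((r,b)=1)=\sum_{q\mid Jb^2}a_q\la(r/q),\qquad\sum_q|a_q|q^{-1/2}\preceq\la^*(J).$$
The first case with $Dq$ in place of $D$, together with the triangle inequality for $F^{1/2}$, gives the result.

In general, tensor $\nu$ with the permutation representation on $\Gamma/\Gamma_0(Ds)=\mathbb P^1(\Z/Ds\Z)$. This replaces $Y_\xi(u/n)$ by $Y_\xi(u/n)\otimes(u:n)$. If $D\mid n$, then $(u:n)=(1:Dy)$ with $y\equiv\bar un/D\pmod s$. The linear form that sends $(1:Dy)$ to $\chi(y)$, and all other points to $0$, has norm at most $\sqrt s$. Applying it to the second tensor factor produces the twist $\chi(un/D)$. So the twist costs at most a factor $s$.
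\end{proof}

\begin{lem}\label{cauchy}
Assume $\mathbf F(\sigma)$. Let $\kappa\in\cK$ have marks $h,h'$. Let $D,\beta,b\in\N$, and let $\chi$ be a real character modulo a divisor $s$ of $(D,b)$. Define $\Sigma$ by
$$C\sqrt{MN}\,\Sigma=\sum_c\sums_{d\bmod c}\kappa(d;c)\sum_{\substack{Dm\equiv\pm dn\ (c)\\(mn,b)=1}}\chi(cmn)\la(\beta m)\la(\beta n)V\Bigl(\frac mM,\frac nN,\frac cC\Bigr).$$
Then, with $\Omega=\max\bigl(\frac{|h|DM}{NC},\frac{|h'|N}{DMC}\bigr)$,
$$\Sigma\preceq\sqrt{s\beta}\,\biggl\{\Bigl((DM)^\sigma+\frac NC\Bigr)^{1/2}\Bigl(N^\sigma+\frac{DM}C\Bigr)^{1/2}+\frac{\sqrt{DMN\Omega}}C\biggr\}.$$
\end{lem}

\begin{proof}
Write the lattice vector $(Dm,n)$ as $j\cdot(m_0,n_0)$, where $(m_0,n_0)$ is primitive in the lattice. Then $j\ll N$ and $j$ is prime to $b$. Fix $j$ and put
$$D'=\frac D{(D,j)},\quad j'=\frac j{(D,j)},\quad M_j=\frac{DM}j,\quad N_j=\frac Nj,\quad L_j=\frac{M_jN_j}C.$$
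The remaining conditions are $D'\mid m_0$ and $(n_0m_0/D',b)=1$. We have $m=j'm_0/D'$ and $s\mid D'$.

By Lemma~\ref{recip} we may sum over $x=u/n_0$ and $x'=u'/m_0$. Since $\pm c\equiv u'n_0\pmod s$,
$$\chi(cmn)=\chi(\pm jj')\,\chi(u'm_0/D').$$
We use $m_0/M_j$, $n_0/N_j$ and $y=L_j|x'-x|$ as coordinates. The weight $V$ is admissible in these coordinates, and the phase in Lemma~\ref{recip} is
\begin{equation}\label{phase}
e\Bigl(\mp\frac{hL_j}{n_0^2y}\Bigr)\,e\Bigl(\mp\frac{h'L_j}{m_0^2y}\Bigr).
\end{equation}
The sizes of its two arguments are the two numbers in the definition of $\Omega$.

Suppose first that $\Omega\le1$. We absorb \eqref{phase} into $V$ and separate the variables. The contribution of $j$ to $C\sqrt{MN}\,\Sigma$ is then $M_jN_j$ times a combination of sums \eqref{poisson} with $L=L_j$. The functions $\alpha$ and $\alpha'$ are as in Lemma~\ref{variant}, with $(N,J,D,s)$ replaced by $(N_j,\beta j,1,1)$ and $(M_j,\beta j',D',s)$ respectively. By Cauchy's inequality and the decay of $\hat w$, the contribution is
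\begin{equation}\label{jbound}
\preceq C\sqrt{\frac s{D'}}\,\la^*(\beta j)^2\Bigl\{(L_j+M_j^{1+\sigma})^{1/2}(L_j+N_j^{1+\sigma})^{1/2}+L_j\sqrt\Omega\Bigr\},
\end{equation}
even without the last term.

Now suppose that $\Omega>1$. The product of the two sizes is $O(C^{-2})$, so the factor of \eqref{phase} with the smaller size can still be absorbed. Assume that the second factor remains; then $L_j\gg M_j^2$. After separating the variables in the weight, we have the left-hand side of \eqref{poisson}, except that $w=w_{m_0}$ now depends on $m_0$. It has bounded support and satisfies $w\ll1$ and $w'\ll\Omega$. Put
$$\Psi(z)=\sum_{x'\in\Q}\alpha'(x')\,\overline{w_{m_0}(L_j(x'-z))}\,Y_{\xi'}(x')\qquad(z\in\R).$$
Since $\Psi(z+1)=\nu(U)\Psi(z)$, we can expand $\Psi(z)=\sum_\ell\hat\Psi(\ell)e(\ell z)$ with $\hat\Psi(\ell)$ in the $e(\ell)$-eigenspace. Our sum equals $\sum_\ell\langle W_\alpha(\ell),\hat\Psi(\ell)\rangle$. The points $x'$ are spaced $\gg M_j^{-2}\gg L_j^{-1}$ apart, so the terms of $\Psi$ have bounded overlap. By Parseval's identity and \eqref{lastar},
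$$\sum_\ell\Bigl(1+\frac{\ell^2}{L_j^2\Omega^2}\Bigr)\|\hat\Psi(\ell)\|^2\ll\frac1{L_j}\sum_{x'\bmod1}|\alpha'(x')|^2\preceq\frac{\la^*(\beta j)^2}{L_jD'}.$$
Cauchy's inequality and Lemma~\ref{variant} now bound the contribution of $j$ by
$$\preceq C\la^*(\beta j)^2(L_j/D')^{1/2}(L_j\Omega+N_j^{1+\sigma})^{1/2},$$
which is within \eqref{jbound}. If the first factor of \eqref{phase} remains, we exchange the roles of $x$ and $x'$. The factor $\sqrt{s/D'}$ then comes from Lemma~\ref{variant}, and \eqref{jbound} follows again.

The expression in braces in \eqref{jbound} is at most $j^{-1}\sqrt{DMN}$ times the one in the statement. It remains to note that, by \eqref{lastar},
$$\sum_{j\ll N}\frac{\la^*(\beta j)^2(D,j)^{1/2}}j\preceq\la^*(\beta)^2\sum_{q\mid D}\frac{\la^*(q)^2}{\sqrt q}\preceq\sqrt\beta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{meansq}]
The statement $\mathbf T(1)$ follows from \eqref{trivial}. We show that
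$$\mathbf T(\sigma)\ \Longrightarrow\ \mathbf F(\sigma')\text{ and }\mathbf T(\sigma')\qquad(0<\sigma\le1).$$
This gives the exponents $1/3,1/5,1/7,\dots$, and hence the proposition. For a given $\e$ only finitely many steps are used.

Assume $\mathbf T(\sigma)$. Fix $w\in C_c^\infty(\R)$ with $\hat w\ge0$ on $\R$ and $\hat w\ge1$ on $[-1,1]$. Put $\alpha_j(u/n)=N^{-1}\la(jn)V(jn/N)$. By positivity and \eqref{poisson},
\begin{align*}
F(\alpha_1;L)&\le\sum_{j\ge1}j^2\sum_\ell\hat w\Bigl(\frac{j^2\ell}L\Bigr)\|W_{\alpha_j}(\ell)\|^2\\
&=L\sum_{j\ge1}\sum_{(x,x')}\alpha_j(x)\overline{\alpha_j(x')}\,\langle Y_\xi(x),Y_\xi(x')\rangle\,w\Bigl(\frac{L(x'-x)}{j^2}\Bigr).
\end{align*}
The terms with $x=x'$ contribute $\preceq L$. To the others we apply Lemma~\ref{recip}. The sum over $j$ removes the primitivity condition. So for each sign we obtain
$$\frac L{N^2}\sum_c\sums_{d\bmod c}\kappa(d;c)\sum_{m\equiv\pm dn\ (c)}\la(m)\la(n)\,\overline{V\Bigl(\frac mN\Bigr)}V\Bigl(\frac nN\Bigr)w\Bigl(\frac{\pm Lc}{mn}\Bigr)e\Bigl(\pm\frac{h(m^2+n^2)}{mnc}\Bigr)$$
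with some $\kappa\in\cK$. On each dyadic range $c\asymp C\ll N^2/L$ the weight is admissible. By Lemma~\ref{closure} we may apply Lemma~\ref{reflect}(1) with $t=B=1$, and such a range contributes
$$\frac{LC}N\,T(\kappa;N,N,C)\preceq\frac{LC}N\Bigl(\frac{C^2}N\Bigr)^\sigma\ll N^{1+3\sigma}L^{-2\sigma}.$$
Thus $F(\alpha_1;L)\preceq L+N^{1+3\sigma}L^{-2\sigma}$. The left-hand side increases with $L$, so we may replace $L$ by $L+N^{1+\sigma'}$ on the right. This proves $\mathbf F(\sigma')$.

Now apply Lemma~\ref{cauchy} with exponent $\sigma'$ and $D=\beta=b=1$. Since $M,N\le r_1Z$ and $\Omega\ll r_1^2$, it gives $T(\kappa;M,N,C)\preceq r_1(Z^{\sigma'}+Z/C)$ for all $\kappa\in\cK$. Lemma~\ref{reflect}(2) then yields $\mathbf T(\sigma')$.
\end{proof}

\subsection{The proof of Theorem~\ref{kloost}}
The kernels that occur in Theorem~\ref{kloost} are
$$\kappa^{(t)}(d;c)=\delta(4\mid c)\,\fg(d;c)\,e(-t^2d/c),\qquad t\in\N.$$
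Their marks $t^2$ are unbounded, so Proposition~\ref{meansq} does not apply directly. We shall move the large part of the mark into the congruence. Let $t_0^2$ be the largest square dividing $t$.

\begin{lem}\label{largemark}
For all $t,g\in\N$ we have $T(\kappa^{(t)}_{2tg};M,N,C)\preceq t_0\,(t,g)^{1/2}r_t$.
\end{lem}

\begin{proof}
It suffices to prove
\begin{equation}\label{goal}
T(\kappa^{(t)}_{2tg};M,N,C)\preceq t_0\,(t,g)^{1/2}r_t\,(1+Z/C).
\end{equation}
Indeed, we may then apply Lemma~\ref{reflect}(2) repeatedly to $\kappa^{(t)}_{2t}$, with $B=t_0$ and $\sigma=1,1/3,1/5,\dots$.

\smallskip
(i) \emph{Reduction of the modulus.} We split the sum according to the value of $(c,4tg)$, which gives $\preceq1$ parts. We may assume $4\mid2tgc$. Put
$$b=(t,2gc),\qquad D_0=t/b,\qquad q_0=2gc/b.$$
If $4\mid D_0q_0$, set $(h,D,q)=(1,D_0,q_0)$. Otherwise set $(h,D,q)=(4a^2,D_0/a,4aq_0)$, where $a=(2,D_0)$. In both cases
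$$\frac{t^2}{2tgc}=\frac{hD}q,\qquad h\in\{1,4,16\},\qquad(D,q)=1,\qquad4\mid Dq.$$
The numbers $b,h,D$ and the ratio $q/c$ are constant on each part. Write $q/c=g_1/b_1$ in lowest terms, so that $c=b_1c_1$ and $q=g_1c_1$ with $c_1\in\N$. Then
\begin{equation}\label{sizes}
b_1\mid b,\qquad bD\mid t,\qquad t/b_1\ll(t,g)D.
\end{equation}

For $4\mid l$ and $\rho>0$ prime to $l$, Gauss's evaluation reads $\fg(\rho;l)=(\frac l\rho)+i(\frac{-l}\rho)$. The moduli $2tgc$ and $Dq$ are divisible by $4$, and their ratio is a rational square. Hence
$$\kappa^{(t)}(\rho;2tgc)=\fg(\rho;Dq)\,e(-hD\rho/q)=\sqrt2\,\vartheta^h(D\rho;q)\,\fg(q\rho;D).$$
The number $D$ is odd or divisible by $4$. So $\fg(\,\cdot\,;D)$ is a combination of at most two real characters modulo $D$, with coefficients of modulus one. Let $\chi$ be the primitive character inducing one of them, and let $s\mid D$ be its conductor. Then $s\in\{s_0,4s_0\}$, where $s_0$ is the squarefree number for which $s_0D$ is a square.

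\smallskip
(ii) \emph{The sum over $d$.} The part of $\sum^*_d\kappa^{(t)}_{2tg}(d;c)\,\delta(m\equiv\pm dn\ (c))$ that belongs to $\chi$ is a bounded constant times
\begin{equation}\label{avg}
\frac{\varphi(2tgc)}{2tg}\ \mathbb E_\rho\bigl[\vartheta^h(D\rho;q)\,\chi(q\rho)\,\delta(m\equiv\pm\rho n\ (b_1c_1))\bigr],
\end{equation}
where $\rho$ is averaged over the units modulo a sufficiently divisible integer. The congruence forces $(m,b_1)=(n,b_1)$. Fix this common value $\beta$, and write
$$m=\beta m_1,\qquad n=\beta n_1,\qquad b_1=\beta b_2,\qquad(m_1n_1,b_2)=1.$$
The congruence becomes $m_1\equiv\pm\rho n_1\pmod{b_2c_1}$.

Let $\rho_0$ be a unit modulo $q=g_1c_1$ with $m_1\equiv\pm\rho_0n_1\pmod{c_1}$. Since $(g_1n_1,b_2)=1$, exactly one lift of $\rho_0$ modulo $b_2q$ satisfies the full congruence, and this lift is a unit. As $(s,q)=1$, the mean of $\chi$ over the lifted class vanishes unless $s\mid b_2$. When $s\mid b_2$, it equals $\chi(\pm m_1n_1)$. So we may assume $s\mid b_2$. On putting $d=D\rho_0$, the expression \eqref{avg} becomes
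$$\beta R\ \chi(\pm g_1c_1m_1n_1)\sums_{d\bmod c_1}\vartheta^h_{g_1}(d;c_1)\,\delta(Dm_1\equiv\pm dn_1\ (c_1)),$$
where
$$R=\frac{g_1\varphi(2tgc)}{2tg\,\beta\,\varphi(b_2q)}=\prod_{p\mid2tg,\ p\nmid b_2q}\Bigl(1-\frac1p\Bigr).$$
Both $R$ and the condition defining our part depend on $c_1$ only through $(c_1,4tg)$. By M\"obius inversion, their product is a combination of the functions $\delta(l\mid c_1)$ with $l\mid4tg$, with coefficients of $\ell^1$-norm $\preceq1$. By Lemma~\ref{closure}, each $\delta(l\mid c_1)\vartheta^h_{g_1}$ lies in $\cK$ and has second mark $h'=0$.

\smallskip
(iii) \emph{Estimation.} We have written $T$ as a combination, with coefficients of $\ell^1$-norm $\preceq1$, of quantities $\Sigma/b_1$. Here $\Sigma$ is the sum of Lemma~\ref{cauchy}, with $(M,N,C,b)$ replaced by $(M/\beta,N/\beta,C/b_1,b_2)$. By \eqref{sizes} we have $b_1D\le t$, so $\Omega\ll tM/N\le r_t^2$. By Proposition~\ref{meansq} we may take $\sigma=0$, and we obtain
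\begin{align*}
\frac\Sigma{b_1}&\preceq\frac{\sqrt{s\beta}}{b_1}\biggl\{\Bigl(1+\frac{b_2N}C\Bigr)^{1/2}\Bigl(1+\frac{b_2DM}C\Bigr)^{1/2}+b_2\sqrt D\,\frac{r_tZ}C\biggr\}\\
&\le\frac{\sqrt{s\beta b_2t}}{b_1}\biggl\{\Bigl(1+\frac N{tC}\Bigr)^{1/2}\Bigl(1+\frac{tM}C\Bigr)^{1/2}+\frac{r_tZ}C\biggr\}
\ll\sqrt{\frac{st}{b_1}}\ r_t\Bigl(1+\frac ZC\Bigr).
\end{align*}
Finally, $st/b_1\ll(t,g)s_0D$ by \eqref{sizes}. Since $s_0\mid b_2\mid b$, the square $s_0D$ divides $t$, and so $s_0D\le t_0^2$. This proves \eqref{goal}.
\end{proof}

We now prove Theorem~\ref{kloost}. By complex conjugation it suffices to treat the upper sign. Let $4\mid c$. We have
$$S(m^2,n^2;c)\,e(2mn/c)=\sums_{d\bmod c}e\bigl(\bar d(m+dn)^2/c\bigr).$$
The function $y\mapsto e(\bar dy^2/c)$ has period $c/2$. Completing the square gives its Fourier expansion
$$e(\bar dy^2/c)=c^{-1/2}\fg(d;c)\sum_{z\bmod c/2}e\Bigl(\frac{2zy-dz^2}c\Bigr).$$
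Write $z=ta$, where $c=2tq$ and $a$ runs over the units modulo $q$, represented by integers prime to $c$. Replacing $d$ by $d\bar a^2$, we find
$$S(m^2,n^2;c)\,e(2mn/c)=c^{-1/2}\sum_{2tq=c}\ \sums_{d\bmod c}\kappa^{(t)}(d;c)\,S(m,dn;q).$$
By \eqref{voronoi} and \eqref{ram}, with the transform taken in the first variable,
\begin{multline*}
\sum_m\la(m)S(m,dn;q)V\Bigl(\frac mN,\frac nN,\frac cC\Bigr)\\
=N\sum_{\eta=\pm1}\sum_{gc'=q}\frac{\mu(g)}g\sum_{m\equiv\eta dn\ (c')}\la(m)V^\eta\Bigl(\frac{mN}{q^2},\frac nN,\frac cC\Bigr).
\end{multline*}
Summing $\kappa^{(t)}(d;c)$ over a class modulo $c'$ gives $2tg\,\kappa^{(t)}_{2tg}(d;c')$. Decompose dyadically into $m\asymp M$, and put $y=t^2MN/C^2$. The sum in Theorem~\ref{kloost} is then
$$\ll C^{3/2}N\sum_\eta\sum_{tg\ll C}\sum_M\frac{\varpi(y)}{tg}\Bigl|T\Bigl(\kappa^{(t)}_{2tg};M,N,\frac C{2tg}\Bigr)\Bigr|.$$
Here $r_t=N/(C\sqrt y)+C\sqrt y/N$, so $\varpi(y)r_t\ll(N/C+C/N)(1+y)^{-9}$. Moreover $\sum_{g\ll C}(t,g)^{1/2}/g\preceq1$ and $\sum_{t\ll C}t_0/t\preceq1$. Lemma~\ref{largemark} therefore gives the bound $C^{3/2}N(N/C+C/N)$, as claimed.\qed

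\section{Proofs of Theorems~\ref{second} and \ref{first}}

\subsection{The Petersson formula on average}
For $Q\in\{1,4\}$ and even $k\ge4$, put
$$\Delta_{k,Q}(m,n)=\delta(m=n)+2\pi i^k\sum_{Q\mid c}\frac{S(m,n;c)}cJ_{k-1}\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr).$$
The Petersson formula \cite[Chapter 14]{IK} states that
$$\sum_{f\in H_k}\omega_f\la_f(m)\la_f(n)=\Delta_{k,1}(m,n).$$
The forms $6^{-1/2}f$ with $f\in H_k$ are part of an orthonormal basis of $S_k(\Gamma_0(4))$. So the Petersson formula of level $4$ gives, for any finite sequence $(a_n)$,
\begin{equation}\label{level4}
\sum_{f\in H_k}\omega_f\Bigl|\sum_na_n\la_f(n^2)\Bigr|^2\le6\sum_{m,n}a_m\bar a_n\Delta_{k,4}(m^2,n^2).
\end{equation}
The next lemma is standard (cf.\ \cite[\S8]{ILS}).

\begin{lem}\label{bessel}
For admissible $u$, let $\cB(x)=\sum_{k\in2\N}i^ku(\frac{k-1}K)J_{k-1}(x)$. If $0<x\le K^{2-\e}$, then $\cB(x)\ll x^2K^{-A}$. For all $x>0$,
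$$\cB(x)=\sum_\pm e^{\pm ix}\cB_\pm(x)+O(K^{-A}),\qquad\text{where}\quad x^j\cB_\pm^{(j)}(x)\ll_jKx^{-1/2}.$$
\end{lem}

\begin{proof}
For $x\le1$, the first bound follows from $|J_l(x)|\le(x/2)^l/l!$. In general, the Jacobi--Anger expansion gives
$$\cB(x)=-\int_\R\hat u(y)\sin\bigl(x\cos(2\pi y/K)\bigr)\,dy.$$
If $x\le K^{2-\e}$, then on $|y|\le K^{\e/4}$ the sine is within $O(K^{-A})$ of a polynomial in $y$ with bounded degree and bounded coefficients. All moments of $\hat u$ vanish, so the first bound follows.

For the second assertion, cut the integral off smoothly to $|y|\le K/4$, at a negligible cost, and substitute $z=K\sin(\pi y/K)$. We obtain $\cB_\pm(x)=\int G_\pm(z)e^{\mp2ixz^2/K^2}dz$, with $G_\pm$ in a bounded set of Schwartz functions. By Parseval's identity this is $\ll Kx^{-1/2}\|\hat G_\pm\|_1$. Applying $x\,d/dx$ replaces $G_\pm$ by $-\frac12(zG_\pm)'$, which gives the bounds for the derivatives.
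\end{proof}

\begin{prop}\label{poly}
For $N\le K^3$ and admissible $V$,
$$\sum_{f\in\cF(K)}\Bigl|\sum_n\la(n)\la_f(n^2)V\Bigl(\frac nN\Bigr)\Bigr|^2\preceq K^2N\Bigl(1+\frac{N^2}{K^4}\Bigr).$$
\end{prop}

\begin{proof}
We have $\omega_f^{-1}\preceq K$. Sum \eqref{level4} against $u(\frac{k-1}K)$, where $u\ge0$ and $u\ge1$ on $[1/2,2]$. The diagonal contributes $O(KN)$. In the remaining terms, decompose dyadically into $c\asymp C$ and apply Lemma~\ref{bessel} with $x=4\pi mn/c$. The ranges $C>N^2K^{\e-2}$ are negligible. Up to a negligible error, each other range gives $K/(N\sqrt C)$ times sums of the form in Theorem~\ref{kloost}. Its contribution is therefore $\preceq KN+KC^2/N$, and the proposition follows.
\end{proof}

\subsection{The second moment}
Write $L_f(s)=L(s,\phi\times\Ad f)$ and $D_f(s)=\sum_n\la(n)\la_f(n^2)n^{-s}$. Inserting $\la_f(p^{2j})=\sin((2j+1)\theta_{f,p})/\sin\theta_{f,p}$ and summing over $j$, we find $D_f(s)=L_f(s)\prod_pP_p(p^{-s})$, where
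$$P_p(X)=\bigl(1+\la(p)X-\la_f(p^2)X^2\bigr)\bigl(1-\la(p)X+X^2\bigr).$$
This polynomial has no linear term, so $P_p(p^{-s})-1\ll(1+\la(p)^2)p^{-2\Re s}$ for $\Re s\ge1/2$. Hence there is $p_0$, independent of $f$, such that $H_f(s)=\prod_{p>p_0}P_p(p^{-s})^{-1}$ is holomorphic and $O_\e(1)$ in $\Re s\ge1/2+\e$. With $E_f(s)=\prod_{p\le p_0}P_p(p^{-s})$ we have
$$L_f(s)E_f(s)=D_f(s)H_f(s).$$

The factor $E_f$ may vanish near $s=1/2$, so we work on a small circle. Fix a small $\e>0$. The product $E_f(\frac12+z)E_f(\frac12-z)$ consists of $O(1)$ factors $1-ap^{\pm z}$ with $p\le p_0$. On $|z|\le\e$, each of them is $\gg\min(1,|z-z_a|)$ for some point $z_a$. So there is a radius $\rho_f\in(0,\e)$ such that the product is $\gg_\e1$ on $|z|=\rho_f$.

Put $G_k(z)=e^{z^2}\gamma_k(\frac12+z)/\gamma_k(\frac12)$. By Stirling's formula, $G_k(x+i\tau)\ll_xK^{2x}e^{-\tau^2/2}$ for $x\ge-1/4$, and $|G_k(z)|\gg K^{-2\e}$ for $|z|\le\e$. The function
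$$\Xi(z)=G_k(z)L_f(\tfrac12+z)E_f(\tfrac12+z)E_f(\tfrac12-z)$$
is entire and even. By the maximum principle, $L_f(1/2)\ll K^{2\e}|\Xi(z_0)|$ for some $z_0$ with $|z_0|=\rho_f$. By Cauchy's theorem and evenness,
$$\Xi(z_0)=\frac1{2\pi i}\int_{(2)}G_k(z)D_f(\tfrac12+z)H_f(\tfrac12+z)E_f(\tfrac12-z)\frac{2z\,dz}{z^2-z_0^2}.$$
Split $D_f$ by a dyadic partition of unity $\sum_N\psi(n/N)=1$. For $N>K^{2+\e}$, moving the contour far to the right shows that the contribution is negligible. For the other $N$ we move it to $\Re z=2\e$. This gives
$$L_f(1/2)\ll1+K^{6\e}\sum_{N\le K^{2+\e}}\frac1{\sqrt N}\int_\R\Bigl|\sum_n\la(n)\la_f(n^2)V_\tau\Bigl(\frac nN\Bigr)\Bigr|e^{-\tau^2/4}\,d\tau,$$
where $V_\tau(x)=e^{-\tau^2/4}x^{-1/2-2\e-i\tau}\psi(x)$. These functions are admissible uniformly in $\tau$, and they do not depend on $f$. Cauchy's inequality and Proposition~\ref{poly} now prove Theorem~\ref{second}.\qed

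\subsection{The first moment}
Put $X=p^{-s}$ and $c_r=\sum_{j\ge0}\la(p^j)\la(p^{j+r})X^{2j+r}$. The factors of $L_p(s,\theta)$ with $j=\pm1$ have the product
$$\sum_{r\in\Z}c_{|r|}e^{2ir\theta}=\sum_{r\ge0}(c_r-c_{r+1})\frac{\sin((2r+1)\theta)}{\sin\theta}.$$
Consequently, for $\Re s\ge2$,
\begin{equation}\label{expand}
L_f(s)=\sum_{a,j,d,r\ge1}\frac{\la(a)\la(j)\mu(d)\la(jdr)\,\la_f(r^2)}{(aj^2dr)^s}.
\end{equation}
We have $c_0=(1+X^2)L_p(2s,\sym^2\phi)$, and the Hecke relation gives $(1+X^2)c_1=\la(p)Xc_0$. Hence
\begin{equation}\label{st}
\frac2\pi\int_0^\pi L_p(s,\theta)\sin^2\theta\,d\theta=\frac{c_0-c_1}{1-\la(p)X+X^2}=L_p(2s,\sym^2\phi).
\end{equation}

Insert \eqref{expand} into the identity
$$L_f(1/2)=\frac2{2\pi i}\int_{(2)}G_k(z)L_f(\tfrac12+z)\frac{dz}z.$$
Multiply by $\la_f(n)^2=\sum_{l\mid n}\la_f(l^2)$ and apply the Petersson formula of level one.

The diagonal terms $r=l$ amount to integrating each $\theta_{f,p}$ against the measure $\frac2\pi\sin^2\theta\,d\theta$. By \eqref{st}, they contribute
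$$\sum_{k\in2\N}u\Bigl(\frac{k-1}K\Bigr)\frac2{2\pi i}\int_{(2)}G_k(z)L(1+2z,\sym^2\phi)\,\varrho(n,z)\frac{dz}z.$$
Here $\varrho(n,z)$ is defined like $\varrho(n)$, with the arguments $1$ and $1/2$ replaced by $1+2z$ and $1/2+z$. It is holomorphic and bounded for $\Re z\ge-1/4$. Moving the contour to $\Re z=-1/4$ gives the main term of Theorem~\ref{first} with an error $O(K^{1/2})$.

In the off-diagonal terms, decompose dyadically into $r\asymp R$. The ranges with $aj^2dR>K^{2+\e}$ are negligible, as we see by moving the contour to the right. For the others we move it to $\Re z=\e$. On this line, Stirling's formula shows that $u(\frac{k-1}K)G_k(z)K^{-2z}e^{|z|^2/4}$ is an admissible function of $(k-1)/K$. Apply Lemma~\ref{bessel} with $x=4\pi rl/c$. Up to a negligible error, only the terms with $R/c\ge K^{2-\e}$ remain, and for these $aj^2dc\le K^{2\e}$. The sum over $r$ then has the shape
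$$\sum_r\la(jdr)\,S(r^2,l^2;c)\,e(\pm2rl/c)\,V(r/R)$$
with $V$ admissible. In the variable $m=jdr$, this is a smooth sum of $\la(m)$ of length at least $K^{2-\e}$, twisted by a function of period $jdc\le K^{2\e}$. It is negligible by \eqref{voronoi}. This proves Theorem~\ref{first}.\qed

\section{Quantitative non-vanishing}

\noindent\emph{Proof of Theorem~\ref{main}.}
Fix a non-zero $u\in C_c^\infty(1,2)$ with $0\le u\le1$. Since $\varrho(n)L(1,\sym^2\phi)>0$, the sum in Theorem~\ref{first} is at least $2c_1K$ for some $c_1=c_1(\phi,n)>0$ and all large $K$.

The central values are real. Also $\la_f(n)^2\ll_n1$ by Deligne's bound, and $\sum_{f\in H_k}\omega_f\ll1$. So if $c_0=c_0(\phi,n)>0$ is small enough, the forms with $L_f(1/2)<c_0$ contribute at most $c_1K$. The forms with $\la_f(n)=0$ contribute nothing.

Let $\mathcal G$ be the set counted in Theorem~\ref{main}. Using $\omega_f\preceq K^{-1}$, Cauchy's inequality and Theorem~\ref{second}, we obtain
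$$K\ll_n\sum_{f\in\mathcal G}\omega_fL_f(1/2)\preceq\frac{(\#\mathcal G)^{1/2}}K\biggl(\sum_{f\in\cF(K)}L_f(1/2)^2\biggr)^{1/2}\preceq(\#\mathcal G)^{1/2}.$$
Hence $\#\mathcal G\ge K^{2-\e}$ for all sufficiently large $K$.\qed

\medskip
\noindent\textbf{Remark.} The argument falls short of a positive proportion. At $N=K^2$, our bound for the off-diagonal terms in Proposition~\ref{poly} has the size of the diagonal, up to a factor $K^\e$. This leaves no room for a mollifier. The usual mollification method would require a further power saving in twisted versions of Theorem~\ref{kloost} at $C=N$, which we have not obtained.

\end{document}
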